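\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fI}{\mathfrak I}
\newcommand{\eps}{\varepsilon}
\newcommand{\mmax}{\mu_{\max}}

\title{Rational connectivity and analytic contractibility\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any non-archimedean field, and let $f:X\to Y$ be a dominant morphism of smooth quasi-projective $K$-varieties with separably rationally connected geometric generic fiber. We show that $f^{\an}:X^{\an}\to Y^{\an}$ is a homotopy equivalence. In particular, smooth separably rationally connected varieties have contractible Berkovich analytifications in every dimension and every characteristic. Brown and Foster proved this for projective varieties over $k((t))$, with $k$ algebraically closed of characteristic $0$. Our proof uses neither resolution of singularities nor the minimal model program.
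\end{abstract}

\maketitle

\section{Introduction}

In this paper, \emph{varieties} are integral and quasi-projective. A \emph{non-archimedean field} is a field that is complete for an ultrametric absolute value, which may be trivial, discrete or dense. The letter $p$ denotes the characteristic of the ground field when this is positive.

\subsection{From Laurent series to arbitrary fields}
Berkovich proved that projective space has contractible analytification over every non-archimedean field \cite{Be90}. Brown and Foster showed that, over Laurent series in characteristic $0$, rational connectivity is enough.

\medskip
\noindent\textbf{Theorem \cite{BF}.} \emph{Let $k$ be algebraically closed of characteristic $0$. A surjective morphism of smooth projective $k((t))$-varieties with rationally connected general geometric fiber induces a homotopy equivalence of analytifications.}
\medskip

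\noindent They left the following question open.

\begin{question}
Does this theorem have a counterpart over other non-archimedean fields?
\end{question}

We answer the question for all fields. The hypothesis is separable rational connectivity (Definition \ref{def:src}), which in characteristic $0$ is the same as rational connectivity.

\begin{theorem}\label{main}
Let $K$ be any non-archimedean field, and let $f:X\to Y$ be a dominant morphism of smooth $K$-varieties. Suppose that the geometric generic fiber of $f$, with its reduced structure, is either a separably rationally connected variety or a smooth Fano variety. Then $f^{\an}:X^{\an}\to Y^{\an}$ is a homotopy equivalence.
\end{theorem}

The morphism need not be proper or separable, and there is no restriction on the characteristic or the dimension. Taking $Y$ to be a point gives the first corollary below. The second then follows from Berkovich's retraction onto the skeleton \cite{Be99}.

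\begin{corollary}
Let $X$ be a smooth variety over a non-archimedean field. If $X$ is geometrically separably rationally connected, or geometrically connected and Fano, then $X^{\an}$ is contractible.
\end{corollary}

\begin{corollary}
Over any complete discrete valuation ring, the special fiber of a proper strictly semistable model of such a variety has contractible dual complex.
\end{corollary}

We do not settle the remaining case in characteristic $p$, that of varieties which are rationally connected only through inseparable families of curves.

The proof in \cite{BF} builds on the work of de Fernex, Koll\'ar and Xu on dual complexes \cite{dFKX}. Burke has recently extended that work to rationally connected fibrations between complex varieties of klt type \cite{Bu}. All three papers rely on resolution of singularities and the minimal model program in residue characteristic $0$. In characteristic $p$ there is a further obstacle. A Mori fibration can be inseparable, so its base does not obviously inherit separable rational connectivity.

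Our proof has two parts. The first decomposes a separably rationally connected function field, up to purely inseparable extensions, into a tower whose steps behave numerically like Fano varieties. It uses Shen's idea of repeatedly dividing by a positive foliation \cite{Sh}, and the slope method for algebraicity of Bost, Bogomolov--McQuillan and Campana--P\u{a}un \cite{Bo,BM,CP}. The second part contracts each step by minimizing over Jensen measures. It rests on a convexity property of Temkin's K\"ahler seminorm \cite{Te}, which we prove with Wronskians. In characteristic $0$, a convexity inequality of this kind for log discrepancies is due to Xu and Zhuang \cite{XZ}.

\subsection{Organization of the paper}
Section \ref{sec:top} collects the topological tools. Section \ref{sec:rc} translates separable rational connectivity into a slope condition. Section \ref{sec:tower} constructs the tower. Section \ref{sec:hom} contracts its steps and completes the proof of Theorem \ref{main}.

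\section{Valuations in Berkovich spaces}\label{sec:top}

\subsection{The Berkovich analytification}
Let $K$ be a field with an ultrametric absolute value. A point of the analytification $X^{\an}$ of a $K$-scheme $X$ is a point of $X$ together with an absolute value on its residue field that extends the one on $K$. For $X$ of finite type, this space is unchanged when $K$ is replaced by its completion or its perfect closure. Finite universal homeomorphisms induce homeomorphisms, and $(X/G)^{\an}=X^{\an}/G$ for a finite group $G$. For a field $F\supset K$ we write $\Val(F)=(\operatorname{Spec}F)^{\an}$. It depends only on the perfect closure of $F$.

\begin{theorem}[{\cite[Theorem 14.2.1]{HL}}]\label{HL}
The analytification of a variety over a non-archimedean field has the homotopy type of a finite simplicial complex.
\end{theorem}

\subsection{Inflation}
We need an equivariant form of the inflation homotopy of \cite{HL}. Let $U$ be affine with \'etale coordinates $x_1,\dots,x_n$ and Hasse derivatives $\partial^I$, and let $Z\subset U^{\an}$ be compact. Hensel's lemma gives bounds $|\partial^If|\le C_fC^{|I|}$ on $Z$. Hence, for small $r\ge0$, the formula
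\[
|f(z_r)|=\max_I|\partial^If(z)|\,r^{|I|}\qquad(f\in\cO(U))
\]
defines a point $z_r\in U^{\an}$ that is continuous in $(z,r)$. It is the image of the Gauss point of the polydisc of radius $r$ around $z$. For $r>0$, it lies over a generic point of $U$ and satisfies
\begin{equation}\label{eq:infl}
|f(z)|\le|f(z_r)|,\qquad|\partial^If(z_r)|\le r^{-|I|}|f(z_r)|.
\end{equation}

\begin{lemma}\label{inflation}
Let a finite group $G$ act on a smooth quasi-projective scheme $X$ over a non-archimedean field. There is an equivariant homotopy $h_\tau:X^{\an}\to X^{\an}$ such that $h_0$ is the identity and, for $\tau>0$, the image of $h_\tau$ lies over the generic points of $X$.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^N$ so that $G$ permutes the coordinates. Each point has a neighborhood covered by finitely many compact sets $Z$ of the following kind. There are standard affine coordinates $x_1,\dots,x_N$, of which the first $n$ are \'etale coordinates along $Z$, such that $|x_i|\le1$ and $|\partial x_i/\partial x_j|\le1$ on $Z$. To find them, choose the largest homogeneous coordinate and the largest Pl\"ucker coordinate of the tangent space.

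For small $r$, uniformly on $Z$, the polydisc defining $z_r$ is the intersection of $X$ with the ball of radius $r$ around $z$ in $\PP^N$. So $z_r$ does not depend on the chart. As $X^{\an}$ is locally compact and $\sigma$-compact, there is a sufficiently small continuous invariant function $r(z)>0$. Put $h_\tau(z)=z_{\tau r(z)}$.
\end{proof}

\subsection{Maps with acyclic fibers}
Call a nonempty compact Hausdorff space \emph{acyclic} if it is connected, its \v{C}ech cohomology with constant coefficients vanishes in positive degrees, and every principal bundle on it with discrete structure group is trivial. Acyclicity passes to filtered inverse limits.

\begin{lemma}\label{vietoris}
\emph{(i)} Let $Z$ be a nonempty connected compact Hausdorff space. Suppose that for every open cover, the identity of $Z$ is homotopic to a map into one member of the cover. Then $Z$ is acyclic.

\emph{(ii)} A proper map $g:A\to B$ with acyclic fibers, between Hausdorff spaces of CW homotopy type, is a homotopy equivalence.
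\end{lemma}

\begin{proof}
Part (i) holds because bundles and classes of positive degree are locally trivial.

In (ii), a principal bundle on $A$ with discrete group is trivial on each fiber, and hence over a neighborhood of each point of $B$. Its transition functions are constant on fibers. So pullback is an equivalence on such bundles, and $g$ is an equivalence on fundamental groupoids. By proper base change, $g$ also induces isomorphisms on cohomology with locally constant coefficients. Now apply Whitehead's theorem.
\end{proof}

\section{Rationally connected varieties}\label{sec:rc}

\subsection{Definitions and first properties}

\begin{definition}[{cf.\ \cite[IV.3.2]{Ko}}]\label{def:src}
A variety $V$ over an algebraically closed field is \emph{separably rationally connected} if there are a variety $M$ and a rational map $u:M\times\PP^1\dashrightarrow V$ such that $u^{(2)}:M\times\PP^1\times\PP^1\dashrightarrow V\times V$ is dominant and separable.
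\end{definition}

This condition is birational, and we will mostly work with fields. A \emph{function field} $F/k$ is a finitely generated extension of a perfect field $k$ that is algebraically closed in $F$. We write $n$ for its transcendence degree and $\FF$ for the perfect closure of $F$. A \emph{good model} of $F/k$ is a normal projective model $X$ that admits a finite universal homeomorphism $\widetilde X/G\to X$, where $\widetilde X$ is a smooth projective $k$-variety and $G$ is a finite group.

\begin{lemma}\label{good}
Every function field has a good model.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.13]{dJ}, there is a smooth projective $\widetilde X$ with an action of a finite group $G$ such that $k(\widetilde X)^G$ is a purely inseparable extension of $F$. This suffices in characteristic $0$. In characteristic $p$, raise the homogeneous coordinates of $\widetilde X/G$ to a large power of $p$, and normalize the image in $F$.
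\end{proof}

\subsection{Lattices and slopes}
We use slopes on all birational models at once, in a formalism close to that of \cite{CM}. Whenever slopes are discussed, we fix a perfect subfield $K\subset k$ over which $k$ has finite transcendence degree. The letter $\cO$ ranges over the valuation rings of $\FF$ that contain $K$. These form a quasi-compact space.

Consider a vector bundle on a projective $K$-variety whose function field is contained in $\FF$. It gives an $\FF$-vector space $V$ and free submodules $V_\cO\subset V$. We call such a family $(V_\cO)$ a \emph{coherent lattice}. A \emph{lattice} on $V$ is a directed union of coherent lattices, so each $V_\cO$ is flat. Vectors and linear maps are \emph{integral} if they are so at every $\cO$.

Subspaces, quotients, tensor products and exterior powers inherit lattices. So do the Frobenius twists $V^{(q)}$ for $q\in p^{\mathbb Z}$. These operations, and finite sums of lattices, preserve coherence, as one sees by blowing up. By quasi-compactness, a coherent lattice contained in a directed union is contained in one of its members.

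A \emph{degree function} $\gamma$ is an additive real function on isomorphism classes of coherent lattices of rank one, which is nonnegative on those that have a nonzero integral vector. Put
\[
\deg_\gamma V=\sup\{\gamma(\det V'): V'\text{ a coherent lattice contained in the lattice of }V\}.
\]
This degree is additive in exact sequences, and it does not decrease along integral bijections.

Suppose that $\deg V<\infty$. The degrees of quotients of $V$ are bounded below, because $V$ contains a direct sum of coherent lattices of rank one. Hence $W\mapsto\deg W$ is bounded above on subspaces, and it is supermodular. The supremum $\mmax(V)$ of $\deg W/\dim W$ is therefore attained. Indeed, take a maximizing sequence of the largest possible dimension; sums of its terms are again maximizing, so the sequence is eventually constant. Thus $V$ has a Harder--Narasimhan filtration. As usual, integral maps $V\to W$ vanish if $\mu_{\min}(V)>\mmax(W)$.

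\begin{lemma}\label{tensor}
We have $\mmax(V^{(q)})=q\,\mmax(V)$ and $\mmax(V\otimes W)\le\mmax(V)+\mmax(W)$.
\end{lemma}

\begin{proof}
The first formula holds because $\FF$ is perfect. For the second we repeat the argument of Ramanan and Ramanathan \cite{RR}. We may assume that $V$ and $W$ are coherent, and then that they are semistable. For a subspace $S\subset V\otimes W$, we must show that
\[
\Lambda=(\det S)^{\dim V\dim W}\otimes\det(V\otimes W)^{-\dim S}
\]
has degree at most $0$. This is a line in a representation of $GL(V)\times GL(W)$ that is defined over the prime field and trivial on the center.

If the line is semistable in the sense of invariant theory, an invariant form over the prime field gives a nonzero integral map from a power of $\Lambda$ to the trivial lattice. Otherwise, Kempf's optimal flags $V_\bullet$ and $W_\bullet$ are defined over the perfect field $\FF$ \cite{Ke}. By \cite[Proposition 1.12]{RR}, a semi-invariant of the Levi subgroup then gives a nonzero integral map from a power of $\Lambda$ to a product of nonnegative powers of the lines $(\det V_i)^{\dim V}\otimes(\det V)^{-\dim V_i}$ and their analogues for $W$. These lines have degree at most $0$.
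\end{proof}

\subsection{Rational connectivity and negativity}
For a function field $L/k$ inside $\FF$, let $\Omega_L$ denote $\FF\otimes_L\Omega_{L/k}$ with the submodules $\cO\cdot d(\cO\cap L)$. These form a lattice, namely the sum of the pullbacks of $\Omega_{\PP^1}$ along the elements of $L$.

\begin{theorem}\label{flat}
Let $A\subset B$ be an extension of valuation rings, with fraction fields $L\subset L'$. Then $\Omega_{B/A}$ is torsion-free in each of the following cases:
\begin{itemize}
\item[(i)] $L'/L$ is finite, of characteristic $p$, and $L'^p\subset L$;
\item[(ii)] $L$ is algebraically closed.
\end{itemize}
\end{theorem}

Part (ii) is \cite[Theorem 6.5.20]{GR}. Part (i) reduces to degree $p$ by the exact sequence of differentials for a tower. In degree $p$, Gabber's theorem \cite[Theorem A.3]{KST} says that $B$ is a filtered union of subalgebras with a $p$-basis over $A$, so $\Omega_{B/A}$ is a filtered colimit of free modules.

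We obtain a version of Ekedahl's exact sequence \cite{Ek}.

\begin{lemma}\label{ekedahl}
Let $L\subset L'\subset L^{1/p}$, and let $\cN=\ker(\Omega_L\to\Omega_{L'})$. There is an exact sequence of lattices
\[
0\to\Omega_L/\cN\to\Omega_{L'}\to\cN^{(1/p)}\to0.
\]
\end{lemma}

\begin{proof}
A $p$-basis adapted to $L'$ shows that $\Omega_L\to\Omega_{L'}\to\Omega_{L^{1/p}}=\Omega_L^{(1/p)}$ is an exact sequence of vector spaces, and that the second map has image $\cN^{(1/p)}$. By Theorem \ref{flat}(i), both maps have torsion-free cokernel at every $\cO$.
\end{proof}

Call $F/k$ \emph{negative for $\gamma$} if $\mmax(\Omega_F)<0$ for the degree function $\gamma$. Call it \emph{negative} if this holds for some $\gamma$.

\begin{proposition}\label{srcneg}
Let $V$ be a variety over the perfect field $k$ such that $V_{\bar k}$ is separably rationally connected. Then $F=k(V)$ is negative.
\end{proposition}

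\begin{proof}
Let $\kappa$ be the function field of $M$, so that $u$ embeds $F$ in $\kappa(\PP^1)$. A coherent lattice pulls back to a vector bundle on a Frobenius cover of $\PP^1$, of some degree $q$, over the perfect closure of $\kappa$. (In characteristic $0$, take $q=1$.) Define $\gamma$ to be the degree on that cover divided by $q$.

The pullback of $\Omega_{F/k}$ is the generic fiber of a subbundle $\mathcal S$ of $(\Omega_{\kappa/\bar k}\otimes\cO_{\PP^1})\oplus\cO_{\PP^1}(-2)$. A global section of $\mathcal S$ is an element of $\Omega_{\kappa/\bar k}$. On $M\times\PP^1\times\PP^1$ it lies in both pullbacks of $\Omega_V$, so it vanishes because $u^{(2)}$ is separable. Thus every summand of $\mathcal S$ has degree at most $-1$. The lattice $\Omega_F$ maps into $\mathcal S$, and so $\mmax(\Omega_F)\le-1$.
\end{proof}

\section{Decomposition into Fano extensions}\label{sec:tower}

\subsection{Foliations}
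Let $L/k$ be a function field inside $\FF$. Let $\cG$ be a quotient of $\Omega_L$ that is defined over $L$, and let $\fg\subset\operatorname{Der}_k(L)$ be the dual subspace. We give $L^m$ the lattice $\cO^m$, and we extend scalars to $\FF$ without comment. For a subspace $N\subset L^m$, put
\[
N^{-1}=L^m,\qquad N^0=N,\qquad N^j=\{a\in N^{j-1}:\fg a\subset N^{j-1}\}.
\]
This sequence stabilizes. Its last term is spanned by vectors killed by $\fg$, as its reduced echelon basis shows.

\begin{lemma}\label{symbol}
Sending $a$ to the function $(\xi_1,\dots,\xi_j)\mapsto\xi_j\cdots\xi_1a \bmod N$ defines an integral injection $N^{j-1}/N^j\to\cG^{\otimes j}\otimes(L^m/N)$.
\end{lemma}

\begin{proof}
For $j\ge1$, differentiation gives a linear injection $N^{j-1}/N^j\to\cG\otimes(N^{j-2}/N^{j-1})$. It is integral because $(\cG_\cO\otimes\cO^m)\cap(\cG\otimes N^{j-2})=\cG_\cO\otimes N^{j-2}_\cO$, by flatness. Now use induction on $j$.
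\end{proof}

We record a special case. Let $A=\cO\cap L$, and let $\fI\subset A\otimes A$ be the ideal of the diagonal. Pair $e=\sum a_i\otimes f_i\in A\otimes A$ with an operator $D$ by $\sum a_iDf_i$. Suppose that $e$ pairs to zero with all products of fewer than $j$ elements of $\fg$. Its pairing with products of $j$ elements is then a tensor, its \emph{$j$-th symbol}. By the Leibniz rule and Lemma \ref{symbol}, applied to the relations among the $f_i$, the symbol lies in $\cG_\cO^{\otimes j}$. It is symmetric if $\fg$ is closed under brackets. If $j!$ is invertible, every integral symmetric tensor over $L$ is the symbol of an element of $\fI^j$.

\begin{lemma}\label{foliation}
Suppose that $L$ has perfect closure $\FF$ and that $\mmax(\Omega_L)\le0$. Let $\cN$ be a nonzero proper step of the Harder--Narasimhan filtration of $\Omega_L$, and put $\cG=\Omega_L/\cN$. Then $\cN$ is defined over $L$, and $\fg$ is closed under brackets. In characteristic $p$, there is a field $L\subset L'\subset L^{1/p}$ such that $\cN=\ker(\Omega_L\to\Omega_{L'})$, $\cG=\Omega_{L/L'^p}$ and $[L':L]=p^{\dim\cN}$.
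\end{lemma}

\begin{proof}
We have $\mmax(\cG)<\mu_{\min}(\cN)\le0$. By Lemma \ref{tensor}, every integral map from $\cN$ to $\cG\otimes\Omega_L^{(1/q)}$, to $\cG\otimes\cG$ or to $\cG^{(p)}$ is zero. We use these three facts in turn.

Suppose that $\cN$ is defined over $L^{1/q}$ with $q>1$. The canonical connection on $L^{1/q}\otimes_L\Omega_{L/k}$ induces an integral map $\cN\to\cG\otimes\Omega_L^{(1/q)}$. This map vanishes, so $\cN$ is defined over $L^{p/q}$. Hence $\cN$ is defined over $L$.

Let $\eta\in\cN$ be defined over $L$ and integral at $\cO$, and lift it to $e\in\fI$. The antisymmetrization of the second symbol of $e$ is $(\xi,\xi')\mapsto\eta([\xi,\xi'])$. This formula therefore defines an integral map $\cN\to\cG\otimes\cG$, which vanishes.

In characteristic $p$, correct $e$ successively by elements of $\fI^2,\dots,\fI^{p-1}$, so that its symbols of order less than $p$ vanish. Let $\sigma\in\cG_\cO^{\otimes p}$ be its $p$-th symbol. As $\xi^p$ is a derivation, $\sigma(\xi,\dots,\xi)=\eta(\xi^p)$. This function of $\xi$ is $p$-linear, so it is an element of $\cG^{(p)}$. Writing $\sigma$ in a basis of a free submodule of $\cG_\cO$ shows that this element is integral. We obtain an integral map $\cN\to\cG^{(p)}$, which vanishes. So $\fg$ is closed under $p$-th powers. By Jacobson's correspondence, we may take $L'^p$ to be its field of constants.
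\end{proof}

For $f_1,\dots,f_m\in L$, not all zero, put $h(f)=\deg\sum\cO f_i\ge0$.

\begin{lemma}\label{count}
Let $\eps>0$ and $r\ge1$, and suppose that we are in one of the following situations.
\begin{itemize}
\item[(0)] The characteristic is $0$, $\fg$ has dimension $r$ and is closed under brackets, and $\mmax(\cG)\le-\eps$. Let $E$ be the field of constants of $\fg$.
\item[($p$)] There are fields $L=F_0\supset F_1\supset\cdots\supset k$ such that $F_i^p\subset F_{i+1}$, $[F_i:F_{i+1}]=p^r$ and $\mmax(\Omega_{F_i/F_{i+1}})\le-\eps p^i$. Let $E=\bigcap F_i$.
\end{itemize}
Then $\dim_E\sum Ef_i\le C(1+h(f)/\eps)^r$, where $C$ depends only on $r$ and the characteristic. In case $(p)$, finitely many elements that are independent over $E$ are independent over $F_i$ for $i\gg0$.
\end{lemma}

\begin{proof}
Put $h=h(f)$ and $D=\dim_E\sum Ef_i$. Let $N_\infty\subset\FF^m$ be spanned by the $E$-linear relations among the $f_i$. We claim that
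\begin{equation}\label{eq:slope}
0\le\deg(\FF^m/N_\infty)\le hD-\eps q(D-q^r)
\end{equation}
for all integers $q\ge1$ in case (0), and for all $q=p^i$ in case ($p$). Taking the least such $q>2h/\eps$ then gives $D\le2q^r$. The first inequality holds for every quotient of $\cO^m$.

In case (0), let $N$ be the space of $L$-linear relations. Then $N^j=N_\infty$ for large $j$, and $\mmax(N^{j-1}/N^j)\le h-j\eps$ by Lemmas \ref{symbol} and \ref{tensor}. The products of fewer than $q$ elements of $\fg$ span a space of dimension at most $q^r$, so $N^{q-1}$ has codimension at most $q^r$. This gives \eqref{eq:slope}.

In case ($p$), let $N_i$ be spanned by the $F_i$-linear relations. It has codimension at most $p^{ir}$. The $N_i$ stabilize to a space that is defined over every $F_i$, and hence over $E$. This space is $N_\infty$, which proves the last assertion. Apply Lemma \ref{symbol} over $F_i$ to $N_i$. It filters $N_i/N_{i+1}$ by pieces that inject into $\Omega_{F_i/F_{i+1}}^{\otimes j}\otimes(\FF^m/N_i)$ with $j\ge1$. By induction, $\mmax(\FF^m/N_i)\le h$ and $\mmax(N_i/N_{i+1})\le h-\eps p^i$. This gives \eqref{eq:slope}.
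\end{proof}

If $\mmax(\Omega_L)=-\eps<0$, we may take $\cG=\Omega_L$ or $F_i=L^{p^i}$. Then $E=k$, and
\begin{equation}\label{eq:northcott}
\dim_k\textstyle\sum kf_i\le C(1+h(f)/\eps)^n.
\end{equation}

\subsection{Moving the degree function}
Say that $F/k$ \emph{splits} if there are a perfect field $k\subsetneq k'\subsetneq\FF$ and negative function fields $E/k$ and $F'/k'$ whose perfect closures are $k'$ and $\FF$.

\begin{proposition}\label{move}
Let $F/k$ be negative for $\alpha$, and let $\beta$ be a degree function with $\deg_\beta\Omega_F<0$. Then either $F/k$ splits, or some finite purely inseparable extension of $F$ is negative for $\beta$.
\end{proposition}

\begin{proof}
Consider the degree functions $(1-\tau)\alpha+\tau\beta$ for $\tau\in[0,1]$. For a lattice of finite degree at both ends, $\deg_\tau$ is affine in $\tau$. So $\mmax$ is a finite supremum of affine functions, and it is continuous. There is a $c>0$ with $\deg_\tau\Omega_F\le-c$ for all $\tau$. Note also that if $L/k$ is negative and $L/E$ is separable, then $E/k$ is negative for the restricted degree function, because $\Omega_E\to\Omega_L$ is an integral injection.

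\emph{Characteristic $0$.} Suppose that $F$ is not negative for $\beta$, and choose $\tau$ with $\mmax(\Omega_F)=0$. Apply Lemma \ref{foliation} to the first Harder--Narasimhan step, and let $E$ be the field of constants of $\fg$. It is algebraically closed in $F$. The monomials of degree at most $m$ in finitely many fixed elements have $h=O(m)$. So Lemma \ref{count} gives $\operatorname{trdeg}(F/E)\le\dim\cG$. Hence $\Omega_{F/E}=\cG$, the extension $F/E$ is negative, and $F/k$ splits.

\emph{Characteristic $p$.} Let $\mathcal L$ be the set of pairs $(L,\tau)$ such that $L/F$ is finite and purely inseparable and $L$ is negative at $\tau$. For such a pair, let $0<\lambda_1\le\dots\le\lambda_n$ be the negatives of the slopes of $\Omega_L$, and put
\[
\sigma_j=\lambda_1+\dots+\lambda_j,\qquad\delta=[L:F]^{1/n}.
\]
Fix a transcendence basis of $F/k$. Apply \eqref{eq:northcott} to the products of a basis of $L/F$ with the monomials of degree at most $m$ in this transcendence basis, and let $m\to\infty$. We find that $\sigma_1\delta$ is bounded on $\mathcal L$. Let $e$ be the largest index such that $\sigma_e\delta$ is bounded on $\mathcal L$, say by $B$.

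\emph{Case $e=n$.} Suppose that no $L$ is negative at $1$. We construct fields $F=L_0\subsetneq L_1\subsetneq\cdots$ and times $0<\tau_0\le\tau_1\le\dots\le1$ with two properties. First, $\mmax(\Omega_{L_i})$ is zero at $\tau_i$ and negative just before $\tau_i$. Second, $\deg_\tau\Omega_{L_i}$ is finite for all $\tau$ and is at most $-c$ for $\tau\ge\tau_i$.

Let $\tau_0$ be the first zero of $\mmax(\Omega_F)$. Given $L_i$ and $\tau_i$, let $\cN$ be the first Harder--Narasimhan step at $\tau_i$, and let $L_{i+1}$ be the field given by Lemma \ref{foliation}. Both $\cN$ and $\Omega_{L_i}/\cN$ have $\mmax<0$ just before $\tau_i$. By Lemma \ref{ekedahl}, so does $\Omega_{L_{i+1}}$. Let $\tau_{i+1}\ge\tau_i$ be the next zero of its maximal slope. The affine function $\deg_\tau\cN$ is negative just before $\tau_i$ and zero at $\tau_i$, so it is nonnegative afterwards. For $\tau\ge\tau_i$ we get
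\[
\deg_\tau\Omega_{L_{i+1}}=\deg_\tau\Omega_{L_i}-(1-1/p)\deg_\tau\cN\le-c.
\]
This completes the construction. Just before $\tau_i$, the field $L_i$ gives a pair in $\mathcal L$ with $\sigma_n\ge c/2$ and $\delta\ge p^{i/n}$. This contradicts $e=n$.

\emph{Case $e<n$.} We show that $F/k$ splits. As $\sigma_{e+1}\delta$ is unbounded, we can choose $(L_0,\tau)\in\mathcal L$ with
\[
\sigma_{e+1}(L_0)\ge\Bigl(3+\sum_{i\ge0}p^{-i/n}\Bigr)\eta,\qquad\text{where }\eta=B/\delta(L_0).
\]
Keep $\tau$ fixed. We construct pairs $(L_i,\tau)\in\mathcal L$ with $[L_{i+1}:L_i]=p^e$ and
\begin{equation}\label{eq:loss}
\sigma_{e+1}(L_{i+1})\ge\lambda_{e+1}(L_i)=\sigma_{e+1}(L_i)-\sigma_e(L_i).
\end{equation}
Suppose that $L_0,\dots,L_i$ are given. We have $\sigma_e(L_j)\le\eta p^{-j/n}$, so \eqref{eq:loss} gives $\lambda_{e+1}(L_i)\ge2\eta>\lambda_e(L_i)$. Hence $\Omega_{L_i}$ has a Harder--Narasimhan step $\cN_i$ of dimension $e$. It satisfies $\deg\cN_i\ge-\eta$, and the quotient $\cG_i$ satisfies $\mmax(\cG_i)\le-2\eta$. Let $L_{i+1}$ be given by Lemma \ref{foliation}. By Lemma \ref{ekedahl}, it is negative at $\tau$, and every subspace $W\subset\Omega_{L_{i+1}}$ satisfies
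\begin{equation}\label{eq:meet}
\deg W\le-\lambda_{e+1}(L_i)\dim(W\cap\cG_i)\le-\lambda_{e+1}(L_i)(\dim W-e).
\end{equation}
The last bound is affine in $\dim W$, so it holds for the Harder--Narasimhan polygon. This proves \eqref{eq:loss}.

Taking $W=\cN_{i+1}$ in \eqref{eq:meet} shows that $\cN_{i+1}\cap\cG_i=0$. So the maps $\cG_i\to\cG_{i+1}$ are bijective. Put $r=n-e$, and choose $x_1,\dots,x_r\in L_0$ whose differentials form a basis of $\cG_0$, and hence of every $\cG_i$. Define
\[
L_\infty=\bigcup L_i,\qquad F_i=L_i^{p^i},\qquad E=\bigcap F_i,
\]
and let $k'\subset L_\infty$ be the perfect closure of $E$. The lattice $\Omega_{L_\infty}$ is the union of the $\cG_i$. Thus $x$ is a $p$-basis of $L_\infty$, and $\mmax(\Omega_{L_\infty})\le-2\eta$. As $\Omega_{F_i/F_{i+1}}=\cG_i^{(p^i)}$, Lemma \ref{count} gives $\operatorname{trdeg}(L_0/E)\le r$.

The monomials in $x$ with exponents less than $p^i$ form a basis of both $L_0/F_i$ and $L_\infty/L_\infty^{p^i}$. So $L_0$ and $L_\infty^{p^i}$ are linearly disjoint over $F_i$. Since $k'\subset L_\infty^{p^i}$, the last assertion of Lemma \ref{count} shows that $L_0$ and $k'$ are linearly disjoint over $E$. In other words, $L_0/E$ is separable. As $\Omega_{L_0/E}$ surjects onto $\cG_0$, the transcendence degree is exactly $r$, and $x$ is a separating transcendence basis. Elements of $L_0$ that are separably algebraic over $E$ lie in every $F_i$, so $E$ is algebraically closed in $L_0$.

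Finally, $L_\infty/L_0k'$ is purely inseparable, and $x$ is a $p$-basis of both fields. So $L_\infty=L_0k'$. Thus $L_\infty/k'$ and $E/k$ are negative function fields, of transcendence degrees $r$ and $e$.
\end{proof}

\subsection{Wronskians and Fano algebras}
Let $F/k$ be a function field with $n\ge1$. Put $\omega=\bigwedge^n\Omega_{F/k}$, $r_l=\binom{n+l}{n}$ and $c_l=lr_l/(n+1)$. For $l\ge1$ and a separating transcendence basis $x$, define
\[
W_l(g_1,\dots,g_{r_l})=\det(\partial^Ig_j)_{|I|\le l}\,(dx_1\wedge\dots\wedge dx_n)^{c_l}\in\omega^{\otimes c_l}.
\]
This is the exterior product of the classes of the $1\otimes g_j$ in $(F\otimes_kF)/\fI^{l+1}$, a space with graded pieces $\operatorname{Sym}^j\Omega_{F/k}$. In particular, it does not depend on $x$. Multiplying every $g_j$ by $g$ multiplies it by $g^{r_l}$. So $W_l$ extends to a $k$-multilinear map $(\omega^{\otimes a})^{r_l}\to\omega^{\otimes(r_la+c_l)}$. Write $J=W_1$. A unitriangular change of basis gives
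\begin{equation}\label{eq:wr}
W_l(\text{monomials of degree $l$ in }s_0,\dots,s_n)=\pm J(s_0,\dots,s_n)^{c_l}.
\end{equation}

\begin{lemma}\label{wrint}
Let $A$ be a valuation ring of $F$, and put $\Omega_A=A\cdot dA\subset\Omega_{F/k}$. Suppose that $A$ contains a field or that $k$ is algebraically closed. Then $W_l(g)\in(\bigwedge^n\Omega_A)^{\otimes c_l}$ whenever all the $g_j$ lie in $A$.
\end{lemma}

\begin{proof}
It suffices to show that the image of $A\otimes A$ induces the submodule $\operatorname{Sym}^j\Omega_A$ on each graded piece. If $\mathbb Q\subset A$, this is the integrality of symbols. Otherwise $\Omega_{A/A\cap k}$ is torsion-free, by Theorem \ref{flat}. Let $\fI_A$ be the ideal of the diagonal in $A\otimes_{A\cap k}A$. The composite
\[
\operatorname{Sym}^j\Omega_{A/A\cap k}\twoheadrightarrow\fI_A^j/\fI_A^{j+1}\to\fI^j/\fI^{j+1}
\]
is then injective for all $j$. So the preimage of $\fI^j$ is $\fI_A^j$, and the claim follows.
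\end{proof}

Let $X\subset\PP^N_k$ be a normal projective model of $F$, with homogeneous coordinates $y_0=1,y_1,\dots,y_N\in F$. Call $s\in\omega^{\otimes a}$ \emph{$b$-regular} if there is a projective birational morphism $X'\to X$ with the following property: over the $i$-th standard chart, $s/y_i^b$ is a section of the image of $(\Omega^n_{X'/k})^{\otimes a}$ in $\omega^{\otimes a}$.

\begin{definition}\label{def:fano}
A \emph{Fano algebra} on $X$ is a bigraded $k$-algebra $R=\bigoplus_{a,b\ge0}R_{a,b}$, where $R_{a,b}\subset\omega^{\otimes a}$ consists of $b$-regular forms, such that:
\begin{itemize}
\item[(i)] $y_0,\dots,y_N\in R_{0,1}$, and each $W_l$ maps $R_{a,b}^{r_l}$ to $R_{r_la+c_l,\,r_lb}$;
\item[(ii)] for some real $t>0$ and $C$, writing $\theta=b-ta$, we have $R_{a,b}=0$ if $\theta<0$, and $\dim R_{a,b}\le C(1+\theta)^n$ otherwise;
\item[(iii)] there are nonzero $R_{a,b}$ with $b>0$ and $\theta/b$ arbitrarily small.
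\end{itemize}
\end{definition}

For example, let $X$ be a smooth Fano variety, embedded by $H=-mK_X$. Then $R_{a,b}=H^0(X,aK_X+bH)$ is a Fano algebra with $t=1/m$.

\begin{theorem}\label{dichotomy}
Let $F/k$ be negative, and let $X\subset\PP^N_k$ be any normal projective model. Then either $F/k$ splits, or $X$ carries a Fano algebra.
\end{theorem}

\begin{proof}
Let $F$ be negative for $\alpha$. Put $\Lambda=\det\Omega_F$. Let $H$ be the coherent lattice on $\FF$ generated by the $y_i$ and by a transcendence basis of $k/K$. It is big on any projective $K$-variety on which these generators define a morphism and whose function field lies in $\FF$. Let $\Gamma_{a,b}$ be the set of elements of $\omega^{\otimes a}$ that are integral for $\Lambda^a\otimes H^b$, and let $R_{a,b}$ be its $k$-span.

At each $\cO$, finitely many forms are $\cO$-multiples of one of them. So (i) follows from Lemma \ref{wrint}. To see that $s\in\Gamma_{a,b}$ is $b$-regular, note that its integrality at a valuation ring of $F/k$ is witnessed by finitely many elements of that ring. By quasi-compactness, finitely many elements suffice for all these rings. Choose $X'$ so that all of these elements are morphisms to $\PP^1$.

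Put $t=\inf\{b/a:a>0,\ \Gamma_{a,b}\ne0\}$. A Jacobian of the $y_i$ shows that $t\le n+1$. If $\Gamma_{a,b}\ne0$, then $a\deg_\alpha\Lambda+b\deg_\alpha H\ge0$. As $\deg_\alpha\Lambda<0$, we get $\deg_\alpha H>0$ and $t>0$. It remains to prove the dimension bound in (ii).

Work in the $\mathbb Q$-vector space of classes of coherent lattices of rank one. Consider the convex cone generated by the effective classes and the classes $-\Lambda'-t'H$, where $\Lambda'\subset\Lambda$ is coherent and $t'<t$ is rational. This cone does not contain $-H$. Otherwise, either $-H$ would be effective, or a positive combination of classes $\Lambda'+t'H$ would be effective. The first contradicts $\deg_\alpha H>0$, and the second contradicts the definition of $t$. As $H$ is big, the Hahn--Banach theorem gives a linear function $\beta$ that is nonnegative on the cone and has $\beta(H)=1$. It is a degree function with $\deg_\beta\Lambda\le-t$.

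Suppose that $F/k$ does not split. By Proposition \ref{move}, some finite purely inseparable extension $L$ of $F$ is negative for $\beta$. For nonzero $s_1,\dots,s_m\in\Gamma_{a,b}$, the functions $f_i=s_i/s_1$ satisfy $h(f)\le a\deg_\beta\Lambda+b\le\theta$. The bound now follows from \eqref{eq:northcott}, applied to $L$.
\end{proof}

\section{Homotopy type of the analytification}\label{sec:hom}

Most of this section is devoted to the following result.

\begin{theorem}\label{fano}
Let $k$ be a perfect field with a nontrivial ultrametric absolute value. Let $X$ be a good model of a function field over $k$, and suppose that $X$ carries a Fano algebra $R$. Then $X^{\an}$ is acyclic.
\end{theorem}

All the data are defined over a countable, perfect, nontrivially valued subfield, and $X^{\an}$ is the inverse limit of the analytifications over such subfields. So we may assume that $k$ is countable.

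Choose general linear forms $x_1,\dots,x_n$ in the $y_i$, so that $(1:x_1:\dots:x_n)$ is a finite separable map $X\to\PP^n$. Choose $0\ne c\in k[x]$ such that this map is \'etale on the affine open set $U=\{y_0c\ne0\}$, and put $\omega_0=dx_1\wedge\dots\wedge dx_n$.

We now extend scalars to $\bar k$, with an extension of the absolute value, and keep the notation $X$, $U$, $F$, $R$. The original analytification is $X^{\an}/D$, where $D$ is the group of isometric automorphisms of $\bar k/k$.

\subsection{Thick sets}
Let $P_m\subset\bar k[x]$ be the space of polynomials of degree at most $m$, and let $B_m=H^0(X,\cO(m))\subset F$. The $i$-th coefficient of the characteristic polynomial of $f\in B_m$ over $\bar k(x)$ lies in $P_{im}$. Each element of $R_{a,b}$ has the form $f\omega_0^a$ with $f\in\cO(U)$. The divisor of $\omega_0$ is supported outside $U$, and $a\le b/t$ when $R_{a,b}\ne0$. So there are fixed integers $\kappa$ and $\kappa'$ such that
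\begin{equation}\label{eq:poles}
c^{\kappa b}f\in B_{\kappa'b}.
\end{equation}

Call a compact set $S\subset U^{\an}$ \emph{thick} if there is an $r>0$ such that $|\partial^If(z)|\le r^{-|I|}|f(z)|$ for all $z\in S$, all $f\in\cO(U)$ and all $I$. A thick set lies in $\Val(F)$, and small inflations fix it pointwise. It lies in a connected thick set: enlarge it to a compact connected subset of $U^{\an}$, inflate, and use \eqref{eq:infl}. Taylor's formula compares its points with the Gauss norm:
\begin{equation}\label{eq:izumi}
C^{-m}\|f\|\le|f(z)|\le C^m\|f\|\qquad(f\in P_m,\ z\in S).
\end{equation}

\begin{lemma}\label{osc}
Let $S$ be thick and $d\ge1$. There is a constant $C$ with the following property. If $g\in F^\times$ is a root of a nonzero polynomial $\sum_{i\le d}p_iT^i$ with all $p_i\in P_m$, then $\log|g|$ varies by at most $Cm$ on $S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. At each $z\in S$, two nonzero terms $p_ig^i$ have the same absolute value. By \eqref{eq:izumi}, $\log|g(z)|$ is within $O(m)$ of one of the numbers $(j-i)^{-1}\log(\|p_i\|/\|p_j\|)$. There are at most $d^2$ of these, and the values of $\log|g|$ on $S$ form an interval.
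\end{proof}

The next proof uses directional Chebyshev constants, as in \cite{Za,WN}.

\begin{lemma}\label{usc}
Let $S$ be thick, $z\in S$ and $\delta>0$. Every $z'\in S$ close enough to $z$ satisfies $|f(z')|\le e^{\delta m}|f(z)|$ for all $m$ and all $f\in B_m$.
\end{lemma}

\begin{proof}
We first treat $f\in P_m$. Put $\|f\|_0=|f(z)|$ and $\|f\|_1=\max(|f(z)|,|f(z')|)$. Index the monomials of $P_m$ by the $\alpha\in\mathbb N^{n+1}$ with $|\alpha|=m$, in lexicographic order. Let $\chi_i(\alpha)$ be the infimum of $\log\|f\|_i$ over the monic $f$ with leading exponent $\alpha$. Each $\chi_i$ is subadditive, and $\chi_i(\alpha)=O(|\alpha|)$ by \eqref{eq:izumi}. The logarithm of the ratio of the two norms on $\det P_m$ is
\[
\Delta_m=\sum_{|\alpha|=m}\bigl(\chi_1(\alpha)-\chi_0(\alpha)\bigr).
\]

Fix $\eps>0$. Choose finitely many exponents $\beta$ with the following property. For large $m$, all but a fraction $\eps$ of the $\alpha$ with $|\alpha|=m$ satisfy $l\beta\le\alpha\le l'\beta$ coordinatewise, for one of these $\beta$ and integers $l\le l'\le(1+\eps)l$. By Fekete's lemma, after replacing each $\beta$ by a multiple, we have $\chi_0(l\beta)\ge l\chi_0(\beta)-\eps l|\beta|$ for all $l$. For $z'$ near $z$, we have $\chi_1(\beta)\le\chi_0(\beta)+\eps$ for each $\beta$. For $\alpha$ as above, subadditivity then gives
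\[
\chi_1(\alpha)\le l\chi_0(\beta)+O(\eps m)\le\chi_0(l'\beta)+O(\eps m)\le\chi_0(\alpha)+O(\eps m).
\]
Hence $\Delta_m=O(\eps m^{n+1})$ for large $m$, with a constant that depends only on $S$.

Suppose that $|f(z')|>e^{\delta d}|f(z)|$ for some $f\in P_d$. Put $l=\lfloor(1-\eta)m/d\rfloor$, where $\eta>0$ is small in terms of $\delta$ and $S$. By \eqref{eq:izumi}, we have $\|\cdot\|_1\ge e^{\delta m/2}\|\cdot\|_0$ on the subspace $f^lP_{m-ld}$ for large $m$. As $\|\cdot\|_1\ge\|\cdot\|_0$ everywhere, we get $\Delta_m\ge\delta\eta^nm^{n+1}/(2\,n!)$. This is impossible for small $\eps$, which proves the lemma for polynomials.

Now let $f\in B_m$, and let $z=z_1,\dots,z_d$ be the extensions to $F$ of $z|_{\bar k(x)}$. Apply the polynomial case to the coefficients of the characteristic polynomial of $f$. For any $\eps>0$ and all $z'$ near $z$, we get
\begin{equation}\label{eq:conj}
|f(z')|\le e^{\eps m}\max_i|f(z_i)|.
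\end{equation}
The union of $S$ with small inflations of the $z_i$ is thick. So \eqref{eq:infl} and Lemma \ref{osc} give $|f(z_i)|\le C^m|f(z)|$. By weak approximation, there is a $g\in F^\times$ with $|g(z_i)|\le C^{-1}|g(z)|$ for all $i>1$. After multiplying $g$ by a polynomial in $x$, we may assume that $g\in B_{m_0}$ for some $m_0$. Applying \eqref{eq:conj} to $fg^m$ gives
\[
|f(z')|\le\bigl(e^{\eps(1+m_0)}|g(z)|/|g(z')|\bigr)^m|f(z)|,
\]
and the lemma follows.
\end{proof}

\subsection{Jensen measures}
All elements of $R$ below are homogeneous. A \emph{seminorm} on $R$ is a submultiplicative family of ultrametric $\bar k$-seminorms on the $R_{a,b}$, with value $1$ at the unit. A \emph{point} is a multiplicative seminorm.

Let $\mathbf c\in R$ be the product of $y_0\in R_{0,1}$, $c\in R_{0,\deg c}$ and $\omega_0\in R_{1,n+1}$. The $(a,b)$-component of $R[1/\mathbf c]$ is $\cO(U)\omega_0^a$. So the points $w$ with $w(\mathbf c)\ne0$ are exactly those of the form
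\[
[z,u,v]:\ f\omega_0^a\in R_{a,b}\longmapsto|f(z)|\,u^av^b\qquad(z\in U^{\an},\ u,v>0).
\]
Put $\nu(w)=\max_iw(y_i)$. Let $\Sigma^0$ be the set of points $w=[z,u,v]$ with $\nu(w)\le1$ that satisfy
\begin{equation}\label{eq:J}
w(J(s_0,\dots,s_n))\le w(s_0)\cdots w(s_n)
\end{equation}
for all $s_0,\dots,s_n$ of the same bidegree. Equivalently,
\begin{equation}\label{eq:J2}
u\,\bigl|(df_1\wedge\dots\wedge df_n/\omega_0)(z)\bigr|\le|f_1(z)|\cdots|f_n(z)|\qquad(f_i\in\cO(U)).
\end{equation}
This says that $u$ is at most the K\"ahler seminorm of $\omega_0$ at $z$. Let $\Sigma$ be the closure of $\Sigma^0$ under pointwise convergence.

\begin{lemma}\label{sigma}
Every $w\in\Sigma$ satisfies $w(W_l(s_1,\dots,s_{r_l}))\le\prod w(s_j)$. For each $s\in R_{a,b}$ there is a constant $C_s$ such that $w(s)\le C_s\nu(w)^b$ on $\Sigma$. In particular, $\Sigma$ is compact and metrizable.
\end{lemma}

\begin{proof}
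We may assume that $w=[z,u,v]\in\Sigma^0$. By \eqref{eq:J2}, the kernel of $z$ is a prime ideal stable under all derivations. As $U$ is smooth and $\bar k$ is perfect, this ideal is zero. So $z\in\Val(F)$, and \eqref{eq:J2} extends to $f_i\in F$ by taking logarithmic differentials. Apply Lemma \ref{wrint} to the valuation ring of $z$. Since $|\bar k^\times|$ is dense, this gives the first inequality after rescaling the arguments.

For the second, take $X'$ as in the definition of $b$-regularity. Cover $X'^{\an}$ by finitely many compact sets on each of which some $s/y_i^b$ is expressed through regular, hence bounded, functions. Then apply \eqref{eq:J2}. The last assertion follows because $R$ is countable.
\end{proof}

For a probability measure $\mu$ on $\Sigma$, put $\bar\mu(s)=\exp\int\log w(s)\,d\mu(w)$. Call $\mu$ a \emph{Jensen measure} for a point $\ell$ if $\ell\le\bar\mu$. The following is the convexity property mentioned in the introduction.

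\begin{proposition}\label{convex}
Let $\mu$ be a Jensen measure for a point $\ell$ with $\ell(\mathbf c)\ne0$. Then $\ell$ has a Jensen measure supported on the compact set $\Sigma_\mu=\{w\in\Sigma:w\le\bar\mu\}$.
\end{proposition}

\begin{proof}
Let $\|s\|$ be the infimum of $\max_i\bar\mu(s_i)$ over all decompositions $s=\sum s_i$ within one bidegree. This is a seminorm with $\ell\le\|\cdot\|\le\bar\mu$. The Wronskian inequalities of Lemma \ref{sigma} hold for $\bar\mu$ by integration, and hence for $\|\cdot\|$ by multilinearity. Let $\rho(s)=\lim\|s^j\|^{1/j}$. This is a power-multiplicative seminorm with $\ell\le\rho\le\bar\mu$.

\emph{Step 1: $\rho$ satisfies \eqref{eq:J}.} Fix $s_0,\dots,s_n$ and $\eps>0$. Choose $C$ such that $\|s_i^j\|\le C(\rho(s_i)+\eps)^j$ for all $i$ and $j$. Each $s_i$ occurs with total exponent $c_l$ on the left of \eqref{eq:wr}. Hence
\[
\|J(s_0,\dots,s_n)^{c_l}\|\le C^{(n+1)r_l}\prod_i(\rho(s_i)+\eps)^{c_l}.
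\]
Take $c_l$-th roots and let $l\to\infty$, so that $r_l/c_l\to0$. Then let $\eps\to0$.

\emph{Step 2: if $\rho(\mathbf cs)\ne0$, then $\rho(\mathbf cs)=w(\mathbf cs)$ for some $w\in\Sigma_\mu$.} Let $\rho'$ be a power-multiplicative seminorm satisfying \eqref{eq:J}, and suppose that $\rho'(g)\ne0$. Put
\[
\rho'_g(s')=\lim_j\rho'(s'g^j)/\rho'(g)^j.
\]
This is a power-multiplicative seminorm with $\rho'_g\le\rho'$ and $\rho'_g(gs')=\rho'(g)\rho'_g(s')$. It satisfies \eqref{eq:J}, because $J(gs_0,\dots,gs_n)=g^{n+1}J(s_0,\dots,s_n)$.

Consider the power-multiplicative seminorms $\rho'\le\rho$ that satisfy \eqref{eq:J} and have $\rho'(\mathbf css')=\rho(\mathbf cs)\rho'(s')$ for all $s'$. This set contains $\rho_{\mathbf cs}$. It is closed under decreasing limits and under $\rho'\mapsto\rho'_g$. By Zorn's lemma it has a minimal element $w$. Then $w=w_g$ whenever $w(g)\ne0$, so $w$ is a point. It satisfies $w(\mathbf c)\ne0$ and $w\le\bar\mu$, and therefore lies in $\Sigma^0\cap\Sigma_\mu$.

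\emph{Step 3.} Step 2 shows that $\Sigma_\mu$ is nonempty and that $\ell(\mathbf c)\ell(s)^j\le\bar\mu(\mathbf c)\max_{\Sigma_\mu}w(s)^j$ for all $j$. Hence $\ell(s)\le\max_{\Sigma_\mu}w(s)$. We conclude with Bishop's argument \cite{Bi}. Consider the continuous functions $\phi$ on $\Sigma_\mu$ such that $j\phi(w)>\log w(s)-\log\ell(s)$ for all $w$, for some $j\ge1$ and some $s$ with $\ell(s)\ne0$. They form an open convex cone that contains the positive functions and no negative function. By the Hahn--Banach theorem, some probability measure on $\Sigma_\mu$ is nonnegative on this cone. It is a Jensen measure for $\ell$.
\end{proof}

Let $h$ run through the homogeneous polynomials in $N+1$ variables over $\bar k$ that have positive degree $d_h$ and coefficients of absolute value at most $1$. We regard $h$ as the element $h(y)\in R_{0,d_h}$. Choose $D$-invariant weights $\eps_h>0$ with sum $1$. For $w\in\Sigma$, define a vector in Hilbert space by
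\[
\mathbf e(w)=\Bigl(\sqrt{\eps_h\,w(h)^{1/d_h}}\Bigr)_h.
\]
Then $\|\mathbf e(w)\|^2$ is bounded above and below by positive multiples of $\nu(w)$. If $\nu(w)>0$, the values $w(h)$ define a point of $X^{\an}$. The unit vector $\mathbf e(w)/\|\mathbf e(w)\|$ depends only on this point, and the same formula embeds the compact space $X^{\an}$ in the unit sphere.

Let $\ell$ be a point with $\ell(\mathbf c)\ne0$ that has a Jensen measure. Its Jensen measures form a compact convex set. Let $V(\ell)$ be the minimum of $\int\|\mathbf e\|^2d\mu$ on this set.

\begin{corollary}\label{min}
There is a nonzero vector $\mathbf r(\ell)$ such that $\mathbf e=\mathbf r(\ell)$ almost everywhere for every minimizing measure. If $\ell,\ell_1,\ell_2$ are such points, with $\ell\le\ell_1$ and $\ell\le\ell_2$, then
\[
V(\ell)\le\langle\mathbf r(\ell_1),\mathbf r(\ell_2)\rangle.
\]
\end{corollary}

\begin{proof}
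Let $\mu$ be a Jensen measure for $\ell$. Proposition \ref{convex} and the inequality of arithmetic and geometric means give
\[
V(\ell)\le\sum_h\eps_h\bar\mu(h)^{1/d_h}\le\int\|\mathbf e\|^2d\mu.
\]
For a minimizer, equality holds throughout, so every $w(h)$ is almost everywhere constant. The average of two minimizers is a minimizer, so these constants do not depend on $\mu$. The constant for $h=y_0$ is at least $\ell(y_0)>0$. For the last assertion, apply the first inequality to the average of minimizers for $\ell_1$ and $\ell_2$.
\end{proof}

\subsection{The contraction}

\begin{proof}[Proof of Theorem \ref{fano}]
Apply Lemma \ref{inflation} to the smooth variety $\widetilde X$ in the definition of a good model. It deforms the identity of $X^{\an}/D$ to a map into a compact subset of $U^{\an}/D$. A further inflation in the coordinates $x$ moves the image into $S/D$, where $S$ is a $D$-invariant thick set. By Lemma \ref{vietoris}(i), it suffices to deform the inclusion $S\to X^{\an}$ equivariantly to maps whose images have arbitrarily small diameter. Fix $z_0\in S$.

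\emph{Step 1: lifting $S$ to $\Sigma$.} For nonzero $s=f\omega_0^a\in R_{a,b}$ and $z\in S$, put $\Delta_z(s)=\log|f(z)|-\log|f(z_0)|$. We claim that
\begin{equation}\label{eq:small}
|\Delta_z(s)-\Delta_z(s')|\le C\theta\qquad(0\ne s,s'\in R_{a,b}).
\end{equation}
Take a large integer $d$, and put $m=\lceil1+d\theta\rceil$. The products $s^is'^{\,d-i}x^I$ with $0\le i\le d$ and $|I|\le m$ lie in $R_{da,\,db+m}$. There are at least $dm^n/n!$ of them, while this space has dimension at most $C(2m)^n$. So they are linearly dependent for some $d$ that does not depend on $a$ and $b$. Lemma \ref{osc}, applied to $s/s'$, gives the bound $C(1+\theta)$. Passing to powers of $s$ and $s'$ gives \eqref{eq:small}.

By Definition \ref{def:fano}(iii), there are nonzero $s_j\in R_{a_j,b_j}$, defined over $k$, with $\theta_j/a_j\to0$. Since $y_0=1$, we have $R_{a,b}\subset R_{a,b+1}$. So \eqref{eq:small} applies to $s^{a_j}$ and $s_j^a$, and gives
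\[
|\Delta_z(s)-a\Delta_z(s_j)/a_j|\le C\max(\theta,\ a\theta_j/a_j).
\]
It follows that $\Delta_z(s_j)/a_j$ converges uniformly to a continuous $D$-invariant function $\psi(z)$, and that $|\Delta_z(s)-a\psi(z)|\le C\theta$. For $\tau\ge0$, put
\[
\hat z=[z,\ u_0e^{-\psi(z)},\ v_0],\qquad\ell_\tau(z)=e^{-\tau\theta}\hat z.
\]
Here a factor such as $e^{-\tau\theta}$ rescales each $R_{a,b}$. Since $S$ is thick, we can choose $u_0,v_0>0$ so small that $\hat z$ and $e^b\hat z$ lie in $\Sigma^0$ for all $z\in S$. As $\theta\ge0$, the Dirac mass at $\hat z$ is a Jensen measure for $\ell_\tau(z)$. For $\tau\ge C$, our estimate says that
\begin{equation}\label{eq:inter}
\ell_{\tau+C}(z_0)\le\ell_\tau(z)\le\ell_{\tau-C}(z_0).
\end{equation}

Let $\Phi_\tau(z)\in X^{\an}$ be the point defined by $\mathbf r(\ell_\tau(z))$. This construction is $D$-equivariant. For $\tau=0$ the Dirac mass is a minimizer, by the inequality of arithmetic and geometric means. So $\Phi_0(z)=z$.

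\emph{Step 2: continuity.} Let $(z_j,\tau_j)\to(z,\tau)$, and write $\ell_j$ and $\ell$ for the corresponding points. Fix $0<\eps<1$. By Lemma \ref{usc} and \eqref{eq:poles}, we have $\ell_j\le e^{\eps b}\ell$ for large $j$. If $\mu$ is a minimizer for $\ell$, then $(1-\eps)\mu+\eps\delta_{e^b\hat z}$ is a Jensen measure for $e^{\eps b}\ell$, and hence for $\ell_j$. Therefore $\limsup V(\ell_j)\le V(\ell)$.

Any weak limit of minimizers for the $\ell_j$ is a Jensen measure for $\ell$, because $\bar\mu(s)$ is upper semicontinuous in $\mu$. By the inequality just proved, it is a minimizer. Thus $\mathbf r(\ell_j)\to\mathbf r(\ell)$, and $\Phi$ is continuous.

\emph{Step 3: shrinking.} The function $\phi(\tau)=V(\ell_\tau(z_0))$ is positive and non-increasing. Apply Lemma \ref{sigma} to a minimizing measure. For each $j$, it gives $e^{-\tau\theta_j}\le C_j\phi(\tau)^{b_j}$, with $C_j$ independent of $\tau$. As $\theta_j/b_j\to0$, we get $\tau^{-1}\log\phi(\tau)\to0$.

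So for every $\eps>0$ there is a $\tau\ge C$ with $\phi(\tau-C)\le(1+\eps)\phi(\tau+C)$. For $z,z'\in S$, write $\mathbf r=\mathbf r(\ell_\tau(z))$ and $\mathbf r'=\mathbf r(\ell_\tau(z'))$. By \eqref{eq:inter} and Corollary \ref{min},
\[
\langle\mathbf r,\mathbf r'\rangle\ \ge\ \phi(\tau+C)\ \ge\ \frac{\phi(\tau-C)}{1+\eps}\ \ge\ \frac{\|\mathbf r\|\,\|\mathbf r'\|}{1+\eps}.
\]
Hence $\Phi_\tau(S)$ has diameter at most $\sqrt{2\eps}$ in the unit sphere.
\end{proof}

\subsection{Proof of the main theorem}
We first put Theorem \ref{fano} in relative form.

\begin{proposition}\label{step}
Let $K$ be a perfect, nontrivially valued non-archimedean field, and let $k$ be the perfect closure of a finitely generated extension of $K$. Suppose that the function field $F/k$ has a good model $X$ that carries a Fano algebra. Then $\Val(F)\to\Val(k)$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
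Spread $\widetilde X$ out, with its $G$-action, to a smooth projective family $\mathcal X\to B$. Here $B$ is a smooth $K$-variety whose function field has perfect closure $k$. Let $A$ be the preimage of $\Val(k)\subset B^{\an}$ in $(\mathcal X/G)^{\an}$. By Lemma \ref{inflation}, the inclusions
\[
\Val(F)\subset A\subset(\mathcal X/G)^{\an}\qquad\text{and}\qquad\Val(k)\subset B^{\an}
\]
are homotopy equivalences. By Theorem \ref{HL}, all of these spaces have CW homotopy type. The map $A\to\Val(k)$ is proper. Its fiber over an absolute value of $k$ is the analytification of $X$ for that absolute value, which is acyclic by Theorem \ref{fano}. Now apply Lemma \ref{vietoris}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $K$ by the completion of its perfect closure does not change the map $f^{\an}$, so we may assume that $K$ is perfect. By Lemma \ref{inflation}, it suffices to show that $\Val(K(X))\to\Val(K(Y))$ is a homotopy equivalence. If $K$ is trivially valued, both spaces are contracted by $|\cdot|\mapsto|\cdot|^\tau$. So assume that $K$ is nontrivially valued.

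Let $k$ be the perfect closure of $K(Y)$, and let $F$ be the function field of the reduced generic fiber over $k$. The map in question is $\Val(F)\to\Val(k)$. We may assume that $n\ge1$. If the fiber is a smooth Fano variety, it is a good model with a Fano algebra, and Proposition \ref{step} applies.

If the fiber is separably rationally connected, then $F/k$ is negative, by Proposition \ref{srcneg}. We prove the assertion for every negative $F/k$, with $k$ as in Proposition \ref{step}, by induction on $n$. Choose a good model by Lemma \ref{good}. If it carries a Fano algebra, Proposition \ref{step} applies. Otherwise $F/k$ splits, by Theorem \ref{dichotomy}. Our map is then the composite
\[
\Val(F)=\Val(F')\longrightarrow\Val(k')=\Val(E)\longrightarrow\Val(k),
\]
where $F'/k'$ and $E/k$ are negative and have transcendence degree less than $n$. Both arrows are homotopy equivalences by induction.
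\end{proof}

\end{document}
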